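\documentclass[11pt,reqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amssymb,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\cN}{\mathcal N}

\title{On the Ruskey-Savage conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1993, Ruskey and Savage asked whether every matching of the $n$-dimensional hypercube, $n\ge 2$, is contained in a Hamilton cycle.
Fink proved this for perfect matchings.
For arbitrary matchings, the strongest known results give a cycle factor, or a cycle through two thirds of the vertices.
We prove the Ruskey-Savage conjecture for all sufficiently large~$n$.

\smallskip\noindent
\textsc{Keywords:} Gray code, Hamilton cycle, hypercube, matching, Ruskey-Savage conjecture
\end{abstract}

\maketitle

\section{Introduction}

The \emph{hypercube}~$Q_n$ has the vertex set $\{0,1\}^n$, and two bitstrings are adjacent if one arises from the other by flipping a single bit.
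Its Hamilton cycles are known as \emph{Gray codes}, and much of their theory asks which constraints they can satisfy.
One may restrict the vertices, as in the middle levels theorem of M\"utze~\cite{Mu} and the central levels theorem of Gregor, Mi\v{c}ka, and M\"utze~\cite{GMM}.
One may also prescribe edges.
The best known problem of the second kind is due to Ruskey and Savage~\cite{RS}: does every matching of~$Q_n$, $n\ge2$, extend to a Hamilton cycle?

Fink~\cite{F1} gave a positive answer for perfect matchings.
This does not settle the problem, as maximal matchings need not be perfect.
The answer is also positive for $n\le5$ (see~\cite{BKG}), for matchings with at most $n^2/16+n/4$ edges~\cite{DF}, and for certain matchings that use at most five directions~\cite{WW}.
Every matching extends to a cycle factor~\cite{F2}, and to a cycle of length at least $\frac23 2^n$~\cite{FM}.
Gregor, Mi\v{c}ka, and M\"utze~\cite{GMM} extended the Greene-Kleitman chain decomposition to a Hamilton cycle.
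For general systems of prescribed paths, the extension problem is NP-complete~\cite{LW}.

The middle levels show how little room there can be.
Let $n=2m+1$, and suppose that the matching pairs up all vertices of levels~$m$ and~$m+1$.
Every Hamilton cycle has exactly $2\binom{2m}{m}$ edges between these levels, and all but a fraction $1/(n+1)$ of them are already prescribed.

\subsection{Our results}

\begin{theorem}\label{thm:main}
There is an $n_0$ such that for all $n\ge n_0$, every matching of~$Q_n$ extends to a Hamilton cycle.
\end{theorem}

The value of~$n_0$ from our proof is very large, and the cases $6\le n<n_0$ remain open.

\subsection{Proof ideas}

We first extend the matching to a system of paths whose ends can be joined in many ways.
Fink's result~\cite{F2} provides a fractional cycle factor, but large edge weights can be unavoidable in it, and rounding them may close short cycles.
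We therefore price the edges by the dual linear program and take an equilibrium, in the manner of Arrow and Debreu~\cite{AD}.
At equilibrium, the edges of large weight lie in layers that the matching traverses almost monotonically.
The layers are then rounded independently.
The main ingredient is Lemma~\ref{lem:core}, which says roughly that most vertices on a nearly tight cut have many cheap edges of small weight.
It rests on the fact that every path of length two lies in a 4-cycle, which is also the basis of the theorems of Pl\"unnecke~\cite{Pl} and of Lehman and Ron~\cite{LR}; see also~\cite{CS}.

We then follow the scheme of~\cite{GMM}: build a cycle factor, and join its cycles, in the end by flipping 4-cycles.
The theorem of Brada\v{c} and Janzer~\cite{BJ} on Hamilton cycles in weak expanders does not apply here, since our edges are partly prescribed and our degrees are too small.
We use the local lemma to lengthen the cycles of a factor in several rounds.
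Cuts are controlled by approximating sets, an idea that goes back to Sapozhenko~\cite{Sa}.

\subsection{Outline of this paper}

Section~\ref{sec:prel} collects tools.
Section~\ref{sec:core} introduces prices and proves Lemma~\ref{lem:core}.
We find the equilibrium in Section~\ref{sec:eq} and round it in Section~\ref{sec:paths}.
Section~\ref{sec:long} constructs cycle factors with long cycles, and Section~\ref{sec:proof} completes the proof.

\section{Preliminaries}\label{sec:prel}

\subsection{Notation}

Throughout, $n$ is large and we omit floors.
A vertex is even or odd according to its number of~1s.
We write $v^j$ and~$e^j$ for the result of flipping bit~$j$ in a vertex~$v$ or an edge~$e$, and $\cN(S)$ for the set of neighbors of~$S$.
Also, $t^\pm:=\max\{\pm t,0\}$.

A \emph{weighting}~$x$ is a nonnegative function on the edges of a bipartite graph.
We write $x(v)$ for the weighted degree of~$v$, $x(S,T)$ for the weight between $S$ and~$T$, and $x(\partial S)$ for the weight leaving~$S$.
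The weighting has \emph{expansion}~$\gamma$ if $x(\partial S)\ge\gamma\min\{|S|,|S^c|\}$ for all~$S$.
The function $\sgn$ is $+1$ on one partition class and $-1$ on the other; in~$Q_n$ it is $+1$ on odd vertices.

A \emph{port graph} has vertices, called \emph{ports}, that are located at vertices of~$Q_n$, at most two at each, such that adjacent ports have adjacent locations.
Distances between ports are measured in~$Q_n$.
If a graph can be oriented with out-degrees at most~$\Lambda$, then by Cauchy-Schwarz the symmetric matrix of any weighting~$J$ satisfies
\begin{equation}\label{eq:norm}
\|J\|^2\le4\Lambda\max_v\sum_uJ_{uv}^2 .
\end{equation}
On any set of $m$ ports we can take $\Lambda=O(\log m)$, by the edge-isoperimetric inequality of the cube.

\subsection{Probabilistic tools}

All our probability spaces are generated by independent variables.
We use the local lemma together with the bound of Haeupler, Saha, and Srinivasan~\cite{HSS} for the conditional distribution.

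\begin{lemma}\label{lem:lll}
Suppose that each of a family of bad events depends on at most $\Lambda$ variables, and that the bad events involving any one variable have total probability at most $\rho\le1/(8\Lambda)$.
Then with positive probability no bad event occurs.
Conditioning on this increases the probability of an event that depends on $q$ variables by a factor of at most~$e^{4\rho q}$.
\end{lemma}

The last bound also holds for events decided by a decision tree of depth~$q$, as we can split them according to the set of queried variables.
A family of bad events is \emph{negligible} if $\Lambda=n^{O(1)}$ and $\rho=n^{-\omega(1)}$.
We always condition on avoiding the negligible families that we specify.
\emph{With high probability} then means with conditional probability $1-O(e^{-n})$.
We need three further facts.
\begin{enumerate}[label=(T\arabic*),leftmargin=10mm]
\item\label{t:local}
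Call a family of random variables, bounded by $n^{O(1)}$, \emph{local} if each has a decision tree of depth $n^{O(1)}$ and changing one underlying variable changes only $n^{O(1)}$ of them.
Let $\Gamma$ be a constant.
By Azuma's inequality along the decision tree, a signed sum of at most $s$ of them deviates from its unconditional mean by more than $sn^{-\Gamma}$ with conditional probability at most $2\exp(-sn^{-2\Gamma-O(1)})$.
\item\label{t:weighted}
Consider a sum of $n^{O(1)}$ indicators with weights at most~$\omega$ and mean~$\mu$.
Suppose that every unweighted subsum is distributed as a sum of independent indicators (put $b=r=1$), or that one variable changes at most $b$ indicators and each value~1 is certified by $r$ variables.
Then the sum is within $s\sqrt{\omega\mu}+s^2\omega$ of~$\mu$, except with probability $n^{O(1)}\exp(-\Omega(s^2/b^2r))$.
To see this, apply Chernoff's or Talagrand's inequality~\cite{MR} to the indicators of weight above~$t$, and integrate over~$t$.
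\item\label{t:sketch}
Let $L$ be a matrix whose columns have norm at most~$n^{-\Gamma}$, and let $g$ be a $\{0,\pm1\}$-vector with at most $s$ nonzero entries.
Then there is a $\{0,\pm n^\Gamma\}$-vector~$\hat g$ with at most $3sn^{-\Gamma}$ nonzero entries and $\|L(g-\hat g)\|^2\le3sn^{-\Gamma}$.
This is Maurey's argument: keep each entry with probability~$n^{-\Gamma}$ and rescale.
We call $\hat g$ a \emph{sketch} of~$g$.
In dimension $O(2^n)$ there are $\exp(O(sn^{1-\Gamma}))$ sketches, and $\hat g=0$ if $s<n^\Gamma/3$.
\end{enumerate}

\subsection{Good weightings}

A weighting~$y$ is \emph{good} if all its degrees are $1+o(1)$, it has expansion $\gamma=n^{-O(1)}$, and uniformly for all vertex sets~$S$,
\begin{equation}\label{eq:good}
\sum_{v\in S}\sgn(v)(y(v)-1)=o\bigl(y(\partial S)+\gamma|S|\bigr).
\end{equation}

\begin{lemma}\label{lem:correct}
The weights of a good weighting can be multiplied by factors in $[\frac12,\frac32]$ so that all degrees in one class are~1 and all degrees in the other class are equal.
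\end{lemma}

\begin{proof}
By~\eqref{eq:good}, the class sizes have ratio $1+o(\gamma)$.
By Hoffman's circulation theorem, it suffices that the required changes of degree have signed sum at most $y(\partial S)/2$ in absolute value on every set~$S$.
Their total signed sum is zero, so we may assume $|S|\le|S^c|$, and then \eqref{eq:good} applies.
\end{proof}

\begin{lemma}\label{lem:sparse}
Let $y$ be a good weighting of a port graph with weights $n^{-\Omega(1)}$.
For every constant~$\Gamma$ there is a constant~$R$ such that the following holds.
Delete some ports and edges, or attach new ports of degree~1 to the old ports.
If the weight $e(v)$ gained or lost by each remaining old port~$v$ is~$o(1)$, and $e$ has sum at most~$n^\Gamma$ on every ball of radius~$R$, then the result is good, with expansion~$\Omega(\gamma)$.
\end{lemma}

\begin{proof}
Let $P$ be the transition matrix of the random walk given by~$y$.
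By~\eqref{eq:norm}, the entries of~$P^R$ are $o(\gamma n^{-\Gamma})$ if $R$ is large.
Moreover $\|1_S-P^R1_S\|_1=O(y(\partial S))$.
Hence
\[\sum_{v\in S}e(v)\le\|e\|_\infty\|1_S-P^R1_S\|_1+\langle e,P^R1_S\rangle=o\bigl(y(\partial S)+\gamma|S|\bigr).\]
This bounds the change in~\eqref{eq:good} and the loss in $y(\partial S)$.
Up to the same error, each new port in~$S$ adds~1 to $y(\partial S)$.
\end{proof}

For the next lemma, let $x$ be a weighting of a port graph with expansion $\gamma=n^{-O(1)}$.
Let $H$ be a random subgraph that is always an induced subgraph minus a matching, and whose vertex and edge indicators are local.
Let $\xi_v$ be the indicator of $v\in H$, let $\theta_v\ge n^{-O(1)}$ be its mean, and let $J_e:=x_e/\Pr[e\in H]$.

\begin{lemma}\label{lem:sample}
Suppose that the following conditions hold for all~$v$.
\begin{enumerate}[label=(\roman*)]
\item We have $x(v)=\theta_v\pm n^{-\omega(1)}$ and $\sum_uJ_{uv}^2\le\zeta$, where $\zeta=n^{-\Omega(1)}$.
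\item For each set~$X$, with probability $1-n^{-\omega(1)}$ we have
$\sum_{u\in X}J_{uv}(\xi_u-\theta_u)=o(1+\sum_uJ_{uv}\theta_u)$.
The failures of this estimate for $X=\cN(v)$, over all~$v$, are covered by a negligible family.
\end{enumerate}
Then with high probability the restriction~$y$ of~$J$ to~$H$ is good, with expansion~$\Omega(\gamma)$.
\end{lemma}

\begin{proof}
Unconditionally, $y$ has mean~$x$.
Comparing the mean of~$y(v)$ with~(ii) gives $\sum_uJ_{uv}\theta_u=1+o(1)$, so all degrees in~$H$ are $1+o(1)$.

Write $J=J_0+J_1$, where $J_0$ is the part of the spectral decomposition with eigenvalues of modulus at least~$\zeta^{1/4}$.
By~\eqref{eq:norm} we have $(J^{2k})_{vv}\le O(\zeta\log n)^k$ for every fixed~$k$.
Hence the columns of~$J_0$ have norm $n^{-\omega(1)}$.

Put $\tau:=\gamma/n$ and let $\Gamma$ be a large constant.
For $S\subseteq V(H)$ of size~$s$, define $S_0:=\emptyset$ and
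\[g_k:=\xi\cdot(1_S-1_{S_k}),\qquad S_{k+1}:=\{v\mid (J(\theta1_{S_k})+J_0\hat g_k)(v)\ge\tfrac12\},\]
where $\hat g_k$ is a sketch of~$g_k$ for~$J_0$.
Let $m(S_k)$ be the number of ports at which $|J((\xi-\theta)1_{S_k})|\ge\frac1{10}$.
We have
\[J1_S=J(\theta1_{S_k})+J_0\hat g_k+J((\xi-\theta)1_{S_k})+J_0(g_k-\hat g_k)+J_1g_k,\]
and $|J1_S-1_S|<\frac15$ at all but $20y(\partial S)$ ports of~$H$.
Therefore
\begin{equation}\label{eq:iter}
\|g_{k+1}\|^2\le20y(\partial S)+m(S_k)+O(n^{-\Gamma}+\zeta^{1/2})\|g_k\|^2 .
\end{equation}
Fix a constant~$k_0$ with $\zeta^{k_0/3}\le\tau$.
As long as $\|g_k\|^2=O(s)$, we have $|S_{k+1}|\le2n|S_k|+O(n^2s)$.

Consider all sets~$S'$ of size at most $n^{k_0+3}s$ that can be generated by at most $k_0$ sketches of vectors with $O(s)$ nonzero entries.
This family does not depend on~$H$.
Choose $\Gamma$ large, and apply~\ref{t:local} and a union bound over $s$ and the sketches.
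With high probability, all these sets satisfy
\[m(S')\le\tau s,\qquad y(\partial S')\ge x(\partial S')-\tau s,\qquad\Bigl|\sum_{v\in S'}\sgn(v)(y(v)-\xi_v)\Bigr|\le\tau s .\]
Now~\eqref{eq:iter} shows that $S':=S_{k_0}$ differs from~$S$ in $\Delta\le21y(\partial S)+O(\tau s)$ ports of~$H$.
The third estimate yields~\eqref{eq:good}.
If $s\le|V(H)|/2$, the second yields $y(\partial S)\ge\gamma(s-\Delta)-\tau s-2\Delta$, and so $y(\partial S)=\Omega(\gamma s)$.
\end{proof}

\section{Prices and the core}\label{sec:core}

Fix a matching~$M$.
We may assume that it is maximal, and by~\cite{F1} that it is not perfect.
The set~$U$ of uncovered vertices is independent and has equally many even and odd vertices.
Let $f_v$ be the edge of~$M$ at a covered vertex~$v$, and let $E'$ be the set of edges not in~$M$.
Put $b(v):=2$ for $v\in U$ and $b(v):=1$ otherwise.
We use the parameters
\[a:=n^{-10^{-6}},\qquad D:=a^{-10},\qquad\eta:=a^{100},\qquad\delta:=a^{120},\qquad\ell:=\delta^{-2}.\]
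We may assume that $M$ uses direction~1 most often.
The two subcubes with a fixed first bit are called \emph{halves}.

\begin{lemma}\label{lem:half}
In each half, the edges of~$E'$ form a graph with expansion $1/(9n^2)$.
In particular, $E'$ connects~$Q_n$.
\end{lemma}

\begin{proof}
If $M$ contains a fraction~$\alpha$ of the edges of some direction in a half, then comparison with direction~1 gives $\alpha\le2(1-\alpha)$, so $\alpha\le\frac23$.
Consider a cut of the half with $t$ edges from~$E'$, and view its edges of direction~$i$ as a vertex set~$K_i$ of~$Q_{n-2}$.
If $e\in K_i$ and $e^j\notin K_i$, then $e$ is incident with a cut edge of direction~$j$, and one of the two is in~$E'$.
So at most $2nt$ edges leave~$K_i$, and $K_i$ or its complement has size at most $2nt$.
In the second case $t\ge2^{n-2}/3-2nt$.
Either way $|K_i|\le9nt$, and the first claim follows as cubes have expansion~1.
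As $M$ is not perfect, some edge of~$E'$ joins the halves.
\end{proof}

\subsection{Prices}

A \emph{height function} $h\colon V(Q_n)\to\mathbb R$ gives the edge~$uv$, with $u$ even and $v$ odd, the \emph{price} $p(uv):=h(v)-h(u)$.
It is \emph{admissible} if $p\ge0$ on~$E'$.
The price $x\cdot p=\sum_v\sgn(v)x(v)h(v)$ of a weighting depends only on its degrees.
We define $c=c(h):=\sum_v\sgn(v)b(v)h(v)$.

Let $f=uv\in M$ and let $j$ differ from the direction of~$f$.
The \emph{$j$-square} of~$f$ consists of $f$, $f^j$, and the \emph{sides} $uu^j$ and~$vv^j$.
The sides have total price $p(f)+p(f^j)$.
If $f^j\notin M$, the square is \emph{single} and has \emph{value}~$p(f^j)$.
Otherwise it is \emph{double}, and its value is the total price of its sides.
Let $nW_0$ be the total price of the edges at~$U$, and let $nW_1$ and $nW_2$ be the total values of the single and the double squares.
Put $W:=W_0+W_1+W_2$.

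Summing the prices of the edges of~$E'$ at all vertices gives $2p(E')=nW+(n-1)p(M)$.
Also $c=\frac2n(p(E')+p(M))-p(M)$.
Hence
\begin{equation}\label{eq:c}
c=\frac{n-2}{n-1}W+\frac{2p(E')}{n(n-1)} .
\end{equation}
If $h$ is admissible, then all values are nonnegative, and a single square of~$f$ has value at least~$p^-(f)$.
Letting $\sigma_f$ be the fraction of squares of~$f$ that are single, we obtain
\[W^-:=\sum_{f\in M}\sigma_fp^-(f)\le2W_1 .\]

\subsection{Smoothings}

A \emph{smoothing} of a matching of~$Q_n$ is a weighting with the same degrees that is a limit of weightings of the form $w_{uv}=\alpha_u\alpha_v$, with $\alpha>0$ and degrees at most~1.
Every matching has one.
Indeed, mix the matching with an $\varepsilon$-fraction of the constant weighting~$1/n$, maximize the entropy among all weightings with these degrees, and let $\varepsilon\to0$ along a subsequence.

\begin{lemma}\label{lem:diamond}
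Let $Z$ be a set of even vertices, and let $B,T$ be disjoint sets of odd vertices with $\cN(B)\cap\cN(T)\subseteq Z$.
Let $w$ be a smoothing with $w(Z,T)\ge|Z|-d$.
Then there is a set $R\subseteq Z$ with $|R|\le2d$ and
\[|\cN(Z\setminus R)\cap B|+\sum_{z\in Z,\,t\in T}w_{zt}^2\le|Z|+8d .\]
\end{lemma}

\begin{proof}
By taking limits, we may assume that $w_{uv}=\alpha_u\alpha_v$.
For $\varepsilon>0$ and numbers $\beta_z\ge\alpha_z$, $z\in Z$, define weightings of the edges between $B$ and~$Z$ and between $Z$ and~$T$ by
\[r_{vz}:=\frac{1/\beta_z}{\varepsilon+\sum_{z'\in\cN(v)\cap Z}1/\beta_{z'}},\qquad q_{zt}:=w(Z,t)\frac{\beta_z}{\sum_{z'\in\cN(t)\cap Z}\beta_{z'}} .\]
Their degrees in $B\cup T$ are at most~1, and $r_{vz}q_{zt}$ is the same for both common neighbors~$z$ of $v$ and~$t$.

Fix $z$, with neighbors $v_i\in B$ and $t_j\in T$, and write $r_i:=r_{v_iz}$ and $q_j:=q_{zt_j}$.
The second common neighbors $z_{ij}$ of $v_i$ and~$t_j$ are distinct vertices of $Z\setminus\{z\}$.
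By Cauchy-Schwarz,
\[(r(z)q(z))^2=\Bigl(\sum_{i,j}\sqrt{r_ir_{v_iz_{ij}}}\sqrt{q_jq_{z_{ij}t_j}}\Bigr)^2\le r(z)\sum_jq_j(1-q_j).\]
Thus $r(z)q(z)\le1$, and if $q(z)\le1$, then $r(z)q(z)\le1-\sum_jq_j^2$.

Choose $\beta\ge\alpha$ to minimize $\sum_{v\in B}\log(\varepsilon+\sum_{z\in\cN(v)\cap Z}1/\beta_z)+2\sum_z\log\beta_z$.
Then $r(z)\le2$ for all~$z$, with equality on $R:=\{z\mid\beta_z>\alpha_z\}$.
So $q(z)\le\frac12$ on~$R$.
On the edges at $Z\setminus R$ we have $q\le w$, while $q(Z,T)=w(Z,T)$.
It follows that $|R|-d\le w(R,T)\le q(R,T)\le|R|/2$, so $|R|\le2d$.
It also follows that $\sum_{z\notin R}(1-q(z))\le d$.
For $z\notin R$,
\[r(z)+\sum_{t\in T}w_{zt}^2\le r(z)q(z)+\sum_jq_j^2+4(1-q(z))\le1+4(1-q(z)),\]
and for $z\in R$ the left side is at most~3.
The sum over~$Z$ is thus at most $|Z|+8d$.
Finally, every vertex of $\cN(Z\setminus R)\cap B$ has $r$-degree tending to~1 as $\varepsilon\to0$.
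\end{proof}

\subsection{The core}

For each direction~$j$, let $x_j$ be a smoothing of the matching formed by the edges~$f^j$ for which the $j$-square of $f\in M$ is single.
Let $\bar x$ be the average of the~$x_j$.
Then $\bar x\cdot p=W_1$.
Moreover, $x_j$ is positive on $f\in M$ only if the $j$-square of~$f$ is single.
For admissible~$h$ this gives
\begin{equation}\label{eq:xbar}
\bar x\cdot p^+\le W_1+W^-\le3W_1 .
\end{equation}
Let $x_j^\circ$ arise from~$x_j$ by deleting all weights above~$1/D$, and let $x^\circ$ be the average of the~$x_j^\circ$.
Repeatedly delete a vertex whose $x^\circ$-degree among the remaining vertices is less than~$\frac1{10}$.
The set~$C$ that remains is the \emph{core}.
It does not depend on~$h$.
Let $g(v)$ be the $(n/5)$th smallest price among the edges of~$E'$ at~$v$.

\begin{lemma}\label{lem:core}
For every admissible~$h$ we have $\sum_{v\notin C}g(v)=O(Dc)$.
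\end{lemma}

\begin{proof}
Both sides are integrals over~$t$ of their values for the admissible functions $1_{\{h>t\}}$, so we may assume that $h$ takes values in $\{0,1\}$.
Let $\Sigma(v)$ be the set of directions of the edges of price~1 at~$v$.
By symmetry, it suffices to show that $O(Dc)$ even vertices~$z\notin C$ have $|\Sigma(z)|\ge3n/4$.

Call a vertex \emph{negative} if it lies on an edge of price~$-1$; such an edge is in~$M$.
For odd~$t$, let $\Theta(t)$ be the set of all~$j$ such that $h(t^j)=1$ and $t^j$ is not negative.
Consider the pairs $(z,j)$ with $z$ even, $|\Sigma(z)|\ge n/2$, and $j\in\Sigma(z)$.
Such a pair is \emph{regular} if
\begin{itemize}
\item $zz^j\notin M$;
\item $z$ and $z^j$ are covered, and the $j$-squares of $f_z$ and $f_{z^j}$ are single of value~0;
\item for $f_z=zt$, the vertex $t^j$ is not negative.
\end{itemize}
By~\eqref{eq:c}, only $O(nc)$ pairs are irregular.
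Indeed, the first condition fails $O(p(E')/n)$ times, and the second fails a further $O(nW)$ times.
If only the third fails, then the $j$-square of $f_{t^j}$ is single of value~1, which also happens $O(nW)$ times.
For a regular pair we have $h(t)=1$, $j\in\Theta(t)$, and $x_j(z)=1$.

For an integer $k\in[n/2,3n/4]$ define
\begin{align*}
Z&:=\{z\text{ even}\mid|\Sigma(z)|\ge k\},&Z_j&:=\{z\in Z\mid j\in\Sigma(z)\},\\
B&:=\{v\text{ odd}\mid h(v)=0,\ v\text{ not negative}\},&T_j&:=\{t\text{ odd}\mid h(t)=1,\ j\in\Theta(t),\ |\Theta(t)|\ge k\}.
\end{align*}
A common neighbor~$z$ of $v\in B$ and $t\in T_j$ has $h(z)=0$ and $\Sigma(z)\supseteq\Theta(t)$, so it lies in~$Z_j$.
If $zt\in M$ and $z$ is in $i$ irregular pairs, then $|\Theta(t)|<k\le|\Sigma(z)|$ holds for at most $i$ values of~$k$.
We can thus fix~$k$ so that this holds for only $O(c)$ edges $zt\in M$.

It follows that there are numbers~$d_j$ with average~$O(c)$ such that $M$ has at least $|Z_j|-d_j$ edges between $Z_j$ and~$T_j$, and $x_j(Z_j,B)\ge|Z_j|-d_j$.
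For the second bound, the weight on edges of price~1 is controlled by~\eqref{eq:xbar}, and $x_j$ covers a negative vertex only if its $j$-square is single of value~1.

We apply Lemma~\ref{lem:diamond} twice.
First take $w=x_j$, with $B$ in the role of~$T$ and $T_j$ in the role of~$B$.
The edges of~$M$ show that $|\cN(Z_j\setminus R)\cap T_j|\ge|Z_j|-3d_j$.
So the squares of the weights of~$x_j$ between $Z_j$ and~$B$ have sum at most~$11d_j$, and
\[x_j^\circ(Z_j,B)\ge|Z_j|-O(Dd_j).\]
Next take a smoothing of the edges of~$M$ between $Z_j$ and~$T_j$.
This gives a set~$R_j$ of size at most $2d_j$ such that $B_j:=\cN(Z_j\setminus R_j)\cap B$ has size at most $|Z_j|+8d_j$.
Consequently, the degrees of~$x_j^\circ$ restricted to $Z_j\cup B_j$ fall short of~1 by a total of $O(Dd_j)$.

Let $B^*$ be the set of vertices that lie in at least $n/3$ of the sets~$B_j$.
All but $O(c)$ vertices of~$Z$ lie in at most $n/6$ of the sets~$R_j$, and the neighbors in~$B$ of such a vertex belong to~$B^*$.
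Averaging over~$j$, the degrees of~$x^\circ$ restricted to $Z\cup B^*$ fall short of~$\frac13$ by a total of $O(Dc)$.
Let $S:=(Z\cup B^*)\setminus C$.
By the definition of the core, the edges meeting~$S$ within $Z\cup B^*$ have weight at most $|S|/10$.
Hence $|S|/3-O(Dc)\le|S|/5$, as required.
\end{proof}

\section{An equilibrium}\label{sec:eq}

Let $\varphi$ be the continuous function that equals~1 on $(-\infty,0]$, equals~0 on $[1,\infty)$, and is linear in between.
For $f\in M$ put $a_f:=\eta+a\sigma_f$.
Given an admissible~$h$ and a weighting~$A$ of~$E'$, we define a weighting $y=y(h,A)$ of~$E'$ as the sum of four contributions.
\begin{enumerate}[label=(Y\arabic*),leftmargin=10mm]
\item\label{y:base}
Every edge of~$E'$ receives~$n^{-3}$, and every edge at~$U$ receives $(1-\eta)/n$.
\item\label{y:star}
Every $v\notin C$ distributes weight~$\delta$ over its edges $e\in E'$, proportionally to $\varphi(p(e)-g(v))$.
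\item\label{y:core}
Every edge $e=uv$ within~$C$ receives $ax_e^\circ/100$.
However, if $u$ and $v$ are covered, then the fraction $\varphi(\max\{p(f_u),p(f_v)\}-3p^+(e))$ of this weight is \emph{dropped}.
For $e\in M$ all of it is dropped.
\item\label{y:side}
The sides of a single square of~$f$ receive $\max\{(1-a)\varphi(p(f)),t_f\}/(n-1)$.
The sides of a double square receive the maximum of $\max\{(1-\eta)\varphi(p(f)),t_f\}/(n-1)$ over its two edges $f\in M$.
\end{enumerate}
Here $t_f:=\min\{\frac12,t_f'+t_f''\}$, where $t_f'$ is the dropped weight at the ends of~$f$, and
\[t_f'':=a^{-1/2}\sum_{uw}\varphi(p(f_u))\,\varphi\bigl(p(f)-3p^-(f_u)\bigr)\,A_{uw}\min\{1,a_{f_u}/A(u)\}.\]
The sum is over all $uw\in E'$ such that $w\in f$, $u$ is covered, and $\sigma_{f_u}\ge\eta^{3/4}$.
The weighting~$y$ is bounded and depends continuously on $(h,A)$.

\begin{lemma}\label{lem:eq}
There are an admissible~$h$ and a weighting~$A$ of the edges of~$E'$ with price~0 such that $A+y(h,A)$ has degrees~$b$.
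\end{lemma}

\begin{proof}
We first bound $y\cdot p$.
By~\eqref{eq:c}, the price of~\ref{y:base} is $(1-\eta)W_0+O(c/n)$.
By Lemma~\ref{lem:core}, the price of~\ref{y:star} is $O(\delta Dc+2^n)$, and $\delta D=o(\eta)$.
The price of~\ref{y:side} is at most
\[\tfrac n{n-1}\bigl((1-a)W_1+(1-\eta)W_2\bigr)-\tfrac12W^-+\sum_ft_fp^+(f)+O(2^n).\]
Weight is dropped from $e=uv$ only if $p(f_u),p(f_v)\le3p^+(e)+1$.
By~\eqref{eq:xbar}, the price of~\ref{y:core} plus $\sum_ft_f'p^+(f)$ is therefore at most $aW_1/5+O(2^n)$.
If $\sigma_f\ge\eta^{3/4}$, then $a_f\le2a\sigma_f$, so $\sum_ft_f''p^+(f)\le12a^{1/2}W^-+O(2^n)$.
Together with~\eqref{eq:c}, this gives
\begin{equation}\label{eq:budget}
y\cdot p\le(1-\eta/2)c+O(2^n).
\end{equation}

Now let $h$ range over a large ball around~0 in the space of all height functions with sum zero, and let $A$ range over $[0,\Lambda]^{E'}$.
Let $h'$ be the admissible function nearest to~$h$, put $y:=y(h',A)$, and let $r(v):=b(v)-y(v)-A(v)$.
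By Kakutani's theorem there is a pair $(h,A)$ such that $A$ minimizes $\tilde A\mapsto\tilde A\cdot p$, where $p$ is given by~$h$, and $h$ minimizes $\tilde h\mapsto\sum_v\sgn(v)r(v)\tilde h(v)$.

Suppose that $r\ne0$.
As $\sum_v\sgn(v)r(v)=0$, the function~$h$ lies on the boundary of the ball, and
\[c(h)-y\cdot p+\Lambda\sum_{e\in E'}p^-(e)<0 .\]
By Hoffman's error bound for linear inequalities, $\|h-h'\|$ is at most a fixed multiple of the last sum.
For large~$\Lambda$, the left side is thus at least $\eta c(h')/2+\|h-h'\|-O(2^n)$, by~\eqref{eq:budget}.
By~\eqref{eq:c} and Lemma~\ref{lem:half}, this is positive if the ball is large enough, a contradiction.

Hence $r=0$, and $A_e\le2<\Lambda$ for all~$e$.
By the minimality of~$A$, we have $p\ge0$ on~$E'$, and $p=0$ on the support of~$A$.
\end{proof}

\section{Path system construction}\label{sec:paths}

We place one port at every covered vertex, and a \emph{first} and a \emph{second} port at every vertex of~$U$.
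An edge added to~$M$ uses up one port at each end, and unused ports are \emph{free}.
If the result has no cycle, then it is a spanning system of paths, each with two free ports.
Put $\kappa:=a^{1/2}$.

\begin{lemma}\label{lem:paths}
$M$ extends to a spanning system of paths with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The free ports in each half carry a weighting with degrees~1, weights $O(\kappa)$, and expansion $n^{-O(1)}$, which only joins ports of different paths.
\item At least $2^n/n^{O(1)}$ paths have their ends in different halves.
\item At least $2^n/n^{O(1)}$ many 4-cycles within the halves consist of free ports of four different paths.
\end{enumerate}
\end{lemma}

The proof takes up this section.

\subsection{Preparing the weights}

Fix $h,A,y$ from Lemma~\ref{lem:eq}.
A \emph{layer} is the set of all ports of one height.
Every edge in the support of~$A$ lies within a layer.
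A covered vertex~$v$ is \emph{low} if $p(f_v)\le0$, and then $A(v)\le a_{f_v}$ by~\ref{y:side}.
For $u\in U$ we have $A(u)\le1+\eta$.
Second ports and the ports of low vertices are \emph{auxiliary}.

An edge~$uw$ between covered vertices with $A_{uw}>0$ is \emph{critical} if $u$ is low and $p(f_w)\le3p^-(f_u)$.
It is \emph{major} if $\sigma_{f_u}\ge\eta^{3/4}$ and \emph{minor} otherwise, and $w$ is its \emph{owner}.
If both ends are low, we choose the owner arbitrarily.
By shifting weight around cycles, we make the support of~$A$ on the other edges a forest, without changing any degrees.
At $u\in U$ we attach the forest edges to the first port.
We then transfer a $2\eta$-fraction of the weight of each such edge~$uw$ to the second port, as a minor critical edge with owner~$w$.

Every auxiliary port now has $A$-degree $O(a)$, and at most~$\eta^{3/4}$ if it is the non-owner of a minor edge.
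By the definition of~$t_f''$, an owner~$w$ of major edges of total weight~$\lambda$ satisfies
\begin{equation}\label{eq:owner}
y(w)\ge\min\{\tfrac12,a^{-1/2}\lambda\}.
\end{equation}
Also $y(v)\ge\delta$ for all~$v$, and $y(v)\ge a/1000$ for $v\in C$, by the definition of~$t_f'$.

We \emph{move} the following weights from $A$ to~$y$: all critical edges whose owner is low or in the core, and the minor edges of every owner whose minor edges have total weight at least~$\eta^{1/2}$.
Afterwards we put $\theta_v:=1-A(v)\ge\delta$ for every port~$v$.

The moved weights and those from~\ref{y:core} are \emph{thick}.
The other weights in~$y$ are \emph{thin}, and they are $O(1/n)$.
At each $u\in U$, we assign the thick weights to the second port, and split all thin weights between the two ports in one common ratio.
This turns $y$ into a weighting~$x$ of the port graph with $x(v)=\theta_v$.
Its thick part~$x'$ satisfies
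\begin{equation}\label{eq:thick}
\sum_u\bigl(x'_{uv}/\theta_u\theta_v\bigr)^2=O(\kappa)\quad\text{for all }v.
\end{equation}
Indeed, the ratios from~\ref{y:core} are $O(1/aD)$ and have sum $O(1/a)$.
The ratios of moved edges are $O(\kappa)$, by~\eqref{eq:owner} for major edges, and they have sum~$O(1)$.

If a forest edge joins ends of $f,f'\in M$ and $p(f)\le0$, then $p(f')>3|p(f)|$.
So if a path or cycle alternates between forest edges and $k\ge2$ edges $f_1,\ldots,f_k$ of~$M$, then
\begin{equation}\label{eq:mono}
\sum_ip(f_i)\ge\frac13\sum_ip^+(f_i)>0 .
\end{equation}
Up to sign, the left side is the change of height.
Thus there is no such cycle, and such a path never returns to a layer that it has left.

\subsection{Rounding}

We round~$A$ in three steps.
The first two are independent in different layers.

\emph{Step~1.}
Root the trees of the forest.
Every port~$v$ with parent~$v'$ independently points to its child~$w$ with probability $A_{vw}/(1-A_{v'v})$, where $A_{v'v}:=0$ for a root.
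With the remaining probability, which is at least~$\delta$, it points nowhere.
The pointers form disjoint paths.
Let $N$ be the matching formed by the first, third, fifth, \ldots\ edge of each of them, among its first $\ell$ edges.
Ports not covered by~$N$ are \emph{monomers}.
The cutoff at~$\ell$ changes the distribution on any $n^{O(1)}$ ports only by $\exp(-n^{\Omega(1)})$, and we suppress such errors.

Every forest edge~$e$ lies in~$N$ with probability~$A_e$.
The probability of a matching is proportional to a product of numbers~$\lambda_e$ over its edges.
We use two consequences of the results of Heilmann and Lieb~\cite{HL} on such distributions in bipartite graphs.
First, being a monomer is negatively correlated for two ports of equal parity, and positively for two of opposite parity.
Second, the number of monomers in a set of ports of equal parity is distributed as a sum of independent indicators.
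(The partition function does not vanish if all monomer weights have positive real part. Multiplying these weights by~$z$ in one class and by~$1/z$ in the other shows that the generating polynomial has only real roots.)

By the first fact $\lambda_e\le A_e/\delta^2$.
Hence a port is a monomer with probability at least $\delta^2/2$, even given that any other ports are monomers.

\emph{Step~2.}
Put $\beta_e:=10a$ for major and $\beta_e:=20\eta^{3/4}$ for minor edges.
Every monomer~$w$ independently \emph{proposes} along at most one of the unmoved critical edges that it owns.
It does so in such a way that $e$ carries a proposal with overall probability $A_e/(1-\beta_e)$.
This is possible, since $\sum_eA_e\beta_e/(1-\beta_e)\le\theta_w/2$ by~\eqref{eq:owner} and $\eta^{5/4}=o(\delta)$.
With probability at least $\theta_w/2$, the port~$w$ is a monomer that does not propose.
Low vertices and core vertices never propose.

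The \emph{trail} of a covered vertex starts with its edge in~$M$, and the trail of $u\in U$ starts with the edge of~$N$ at its first port, if there is one.
A trail alternates between $M$ and~$N$ until it reaches a monomer or a first port.
It is \emph{bad} if it has more than $\ell$ edges or ends at a vertex that proposes to a second port.
Given any outcome in its starting layer,
\begin{equation}\label{eq:bad}
\text{a trail is bad with probability at most }6\eta .
\end{equation}
To see this, expose the layers as the trail enters them.
By~\eqref{eq:mono}, it enters a new layer whenever it arrives along~$M$ at a vertex~$w$ that is not low.
The probability that $w$ proposes to a second port is at most $5\eta$ times the probability that $N$ joins~$w$ to a first port, and the latter event ends the trail.
Moreover, the trail stops in each new layer with probability at least~$\delta$.

\emph{Step~3.}
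Every auxiliary port is independently \emph{closed} with probability~$\eta$.
A proposal from~$w$ to an auxiliary port~$u$ is rejected in each of the following cases:
\begin{itemize}
\item $u$ is closed, is covered by~$N$, or receives another proposal;
\item $u$ is low, and its partner in~$M$ is covered by~$N$ or receives a proposal;
\item $u$ is a second port, and the trail of~$w$ or of~$u$ is bad.
\end{itemize}
Given the proposal along~$e$, these cases have total probability at most~$\beta_e$.
For the first case use the correlation inequalities, and for the third use~\eqref{eq:bad}.
In the second case $p(f_u)<0$, as $w$ is not low, so the partner lies in another layer.
With a further independent coin we raise the probability of rejection to exactly~$\beta_e$.

We add $N$ and the accepted proposals to~$M$.
Every edge~$e$ is added with probability~$A_e$, so every port~$v$ is free with probability~$\theta_v$.

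The result has no cycle.
If a low vertex accepts a proposal, then its partner is free.
By~\eqref{eq:mono}, a cycle would therefore contain an accepted proposal from some~$w$ to a second port.
As the trail of~$w$ is not bad, it ends at the first port of a vertex $u'\in U$.
Then the trail of~$u'$ is bad, so the second port of~$u'$ is free, a contradiction.
The same argument shows that a path consists of $O(1)$ trails and proposals.
With high probability all paths have length $O(n^2)$.
We stop following a path at that length, which makes all indicators below local.

\subsection{Usable edges}

An edge of the port graph is \emph{usable} if its ends are free ports of different paths.

Any bounded set of ports is free with probability $\delta^{O(1)}$, as it suffices that they are monomers, do not propose, and are closed if auxiliary.
An edge of~$E'$ is usable if its ends and the partner of a covered end are free.
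This has probability at least~$\delta^{20}$.

We claim that a thick edge~$uv$ is usable with probability $\Omega(\theta_u\theta_v)$.
By the correlation inequalities, both ends are monomers that neither make nor receive a proposal with probability at least $\theta_u\theta_v/5$.
Suppose that they are the ends of one path.
There are three cases.
\begin{itemize}
\item The path is a single trail.
If $u$ or~$v$ is a second port, this is impossible by parity.
Otherwise \eqref{eq:mono} gives $3p(uv)\ge\max\{p(f_u),p(f_v)\}$ and $p(uv)>0$.
Then the weight of~$uv$ in~\ref{y:core} was dropped and $uv$ was not moved, so it is not thick.
\item The path contains a proposal to a low vertex.
This vertex is the partner of $u$ or~$v$ along an edge of negative price.
As $p(uv)\ge0$, it lies in neither of the layers of $u$ and~$v$.
So it receives a proposal with probability $O(a)$, independently of these layers.
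\item The path contains a proposal to a second port, but none to a low vertex.
By the argument that excluded cycles, the trail of $u$ or~$v$ is bad.
This has probability at most~$12\eta$.
\end{itemize}
Since $\theta_u\theta_v\ge\eta^{1/2}/2$ for thick edges, the claim follows.

Let $J_e$ be $x_e$ divided by the probability that $e$ is usable.
The thin part of~$J$ is at most~$n^{-0.9}$.
With~\eqref{eq:thick} and its proof we get $J_e=O(\kappa)$ and $\sum_uJ_{uv}^2=O(\kappa)$.

\subsection{Separating the halves}

\emph{Step~4.}
We also round the weights of~$x$ in direction~1.
Select every such edge~$e$ independently with probability~$2J_e$.
A usable selected edge is added if no other edge is selected at the free ports of its two paths, and if a further coin succeeds.
We choose the coin so that, given Steps~1--3, a usable edge~$e$ is added with probability exactly~$J_e$.
No cycle arises, and $e$ is added with overall probability~$x_e$.

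We delete direction~1 from~$x$, and update $\theta$ and~$J$.
This changes them by factors $1+O(\kappa)$.
We now apply Lemma~\ref{lem:sample} to each half, where $H$ consists of the free ports and the usable edges.
The expansion of~$x$ follows from~\ref{y:base} and Lemma~\ref{lem:half}, and we have checked condition~(i).
We check~(ii) separately for the thin and the thick part of~$J$.
In both parts, an auxiliary port can only be used up in Steps~1--3 if it is covered by~$N$ or receives a proposal, which has probability $O(a)$.
A port can only be used up in Step~4 if it is a monomer with a selected edge, and given Steps~1--3 a selected edge has probability $O(\kappa)$.
For these losses, concentration of the upper bounds suffices.

\emph{Thin part.}
It is enough to control the weighted numbers of monomers, proposing ports, ports whose proposal is rejected, ports receiving a proposal, and monomers with a selected edge.
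In the last count we separate those whose proposal is accepted, by the same decomposition.
Each indicator has a certificate of size $\ell^{O(1)}$, and one variable changes $\ell^{O(1)}$ of them.
So \ref{t:weighted} applies with $s=n^{0.3}$, and the failure probability is at most $\exp(-\sqrt n)$.
A variable can only affect ports within distance~$O(\ell)$, of which there are $n^{O(\ell)}$.
After splitting the failures by the set of queried variables, they form a negligible family.
In the same way we ensure that every vertex has at least $\sqrt n$ neighbors in its half with a free port.

\emph{Thick part.}
A core port that is not auxiliary is free after Step~3 exactly if it is a monomer.
Thick neighbors of~$v$ that are neither auxiliary nor in the core have total $J$-weight $O(\eta^{1/4})$, and we ignore them.
All remaining sums are weighted sums of monomer indicators of equal parity within distance two of~$v$, possibly thinned by independent choices.
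Their weights are $O(\kappa)$, so \ref{t:weighted} applies with $s=a^{-1/10}$.

To obtain a negligible family here, call a downward path in the forest \emph{unlikely} if it consists of pointers with probability less than~$n^{-3}$.
Take as bad events all pointer paths with $\ell$ edges, and all systems of $\log n$ disjoint minimal unlikely pointer paths that end within distance two of a common vertex.
The downward paths through any given port have total probability $O(\delta^{-2})$, so these events are negligible.
Now approximate the monomer indicators by following pointers upwards only until the path becomes unlikely.
Outside the bad events, this changes at most $\log n$ indicators near any~$v$, and hence changes our sums by~$o(1)$.
So the approximate sums also fail to be concentrated only with probability $n^{-\omega(1)}$.
Every variable affects only $n^{O(1)}$ of them, so these failures are negligible as well.

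Thus with high probability both halves carry good weightings.
By~\ref{t:local}, properties (ii) and~(iii) of Lemma~\ref{lem:paths} also hold with high probability.
For~(ii), note that $M$ has at least $2^n/(4n)$ edges in direction~1.

\subsection{Balancing}

By Lemma~\ref{lem:correct}, it remains to make the numbers of even and odd free ports in each half equal.
Let $Y$ be the set of edges of~$E'$ in direction~1.
Split it into $Y_+$ and~$Y_-$ by the parity of the end in the first half, and let $m_\pm$ be the number of added edges from~$Y_\pm$.
The halves are balanced exactly if $m_+-m_-$ equals a certain integer~$m$.
As $A+y$ has degrees~$b$, the mean of $m_+-m_-$ is $m\pm n^{-\omega(1)}|Y|$.
Let $\Gamma$ be a large constant.

Suppose first that $|Y|\ge n^{3\Gamma}$.
Every edge of~$Y_+$ is joined to an edge of~$Y_-$ by an edge of~$M$ and vice versa, so $|Y_\pm|\ge|Y|/3$.
By~\ref{t:local}, with high probability $|m_+-m_--m|\le n^{-\Gamma}|Y|$, and each of $Y_+,Y_-$ has at least $|Y|/n$ usable edges.
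We greedily add the required number of them, such that the ends of the paths involved in different additions are far apart.
We delete any edge between the two ends of a new path.
By Lemma~\ref{lem:sparse} the weightings remain good.

Suppose next that $|Y|<n^{3\Gamma}$, and by symmetry that $m\ge0$.
Being a bounded integer, $m_+-m_-$ is at least~$m$ with probability $\Omega(1/|Y|)$.
By Lemma~\ref{lem:lll} this remains true after conditioning.
Take such an outcome, and remove $m_+-m_--m$ added edges of~$Y_+$.
This frees $n^{O(1)}$ new ports.
Orient the graph between them and the old free ports of their halves with out-degrees $O(\log n)$.
Every new port spreads weight~1 evenly over its incoming edges from other paths.
The degrees of the old ports grow by $O(\log n/\sqrt n)$, so Lemma~\ref{lem:sparse} applies again.

In both cases (ii) and~(iii) are preserved, and Lemma~\ref{lem:paths} is proved.

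\section{Cycle factors with long cycles}\label{sec:long}

A \emph{network} is a set of \emph{nodes}, each with an \emph{out-port} and an \emph{in-port}, together with a weighting~$x$ of a port graph on these ports.
Every edge joins the out-port of one node to the in-port of another, and is called an \emph{arc}.
All degrees are~1 and all weights are $O(\kappa)$.
The port graph has at most four components, called \emph{parts}, each with at least $2^n/n^{O(1)}$ ports and expansion $\gamma=n^{-O(1)}$.
A perfect matching of the ports is a \emph{cycle factor} of the nodes.

Join two parts if at least $2^n/n^{O(1)}$ nodes have a port in both.
The network is \emph{linked} if this connects all parts.
A \emph{flipping 4-cycle} is a 4-cycle of~$Q_n$ with a port at each vertex, such that these ports lie in one part and belong to four different nodes, and out-ports and in-ports alternate.

Put $d:=\kappa^{-1/100}$.
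By~\eqref{eq:norm}, a weighting with weights $O(\kappa)$ and bounded degrees satisfies
\begin{equation}\label{eq:spread}
\|x|_S\|\le\kappa^{1/3}\quad\text{for every set $S$ of at most $\exp(d^4)$ ports.}
\end{equation}
In particular, for fixed~$k$, a random walk with $k$ such steps ends at any given port with probability $O(\kappa^{k/3})$, even if fixed bijections are applied between the steps.

\begin{lemma}\label{lem:color}
For $K\le d^4$, the nodes of a network can be split into $K$ classes such that the following holds in every part.
\begin{enumerate}[label=(\roman*)]
\item For all $i,j$, there is a weighting~$x_{ij}$ between the out-ports of class~$i$ and the in-ports of class~$j$, with weights $O(K\kappa)$ and expansion $\Omega(\gamma/K)$.
Its degrees are $1\pm n^{-\omega(1)}$, and exactly~1 if $i=j$.
\item The ports of any cyclically ordered set of at least three classes carry a weighting with degrees~1, weights $O(K\kappa)$, and expansion $\gamma/K^{O(1)}$, in which every arc advances by one or two classes.
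\end{enumerate}
For constant~$K$, every class inherits the properties of being linked and of having $2^n/n^{O(1)}$ flipping 4-cycles.
\end{lemma}

\begin{proof}
View each node as an edge from the part of its in-port to the part of its out-port.
This multigraph is Eulerian, so the nodes split into groups of at most four that form directed cycles.
Choosing the groups greedily, in all but $n^{O(1)}$ of them the ports of different members have distance more than two.
We delete the arcs within groups and restore the degrees, by Lemmas~\ref{lem:sparse} and~\ref{lem:correct}.

Assign the groups to classes independently at random.
In every part, each class then has equally many out-ports and in-ports.
Lemma~\ref{lem:sample} applies to~$x/K$ for each pair~$i,j$, by Hoeffding's inequality.
Together with Lemma~\ref{lem:correct} and~\ref{t:local}, this gives (i) and the last claim.
For~(ii), add the weightings $x_{i,i+1}$ and $x_{i,i+2}$.
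Each is regular on both sides, and they are arranged in a single cycle.
So suitable multipliers $\frac12\pm n^{-\omega(1)}$ give degrees~1.
\end{proof}

Given a cycle factor, a \emph{relay} is a sequence $e_0,\ldots,e_k$ of its arcs such that the out-port of~$e_{i-1}$ is adjacent to the in-port of~$e_i$ for all~$i$.
To \emph{apply} the relay, we delete these arcs and add the $k$ connecting arcs.

\begin{lemma}\label{lem:long}
For every constant~$\Gamma$, every network has a cycle factor in which all cycles have length at least~$n^\Gamma$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:color}~(ii) with $K=d^4$ gives a cycle factor with all lengths at least $L=d^4/2$.
It suffices to show that if all networks admit the bound~$L=n^{O(1)}$, where $L\ge d^4/2$, then they admit the bound~$dL$.
We choose constants $j_0,r,k,m$ in this order, each large in terms of the previous ones and of the exponents of $d$, $L$, and~$\gamma$.
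Put $\tau:=\gamma/n$.

\emph{Terminals.}
Split the nodes into classes indexed by $\mathbb Z_{km}$.
Let $F$ be a union of cycle factors of the classes, with all lengths at least~$L$.
Color the arcs of~$F$ red or blue at random.
By Lemmas~\ref{lem:sample} and~\ref{lem:correct}, the out-ports of either color in class~$i$ and the in-ports of either color in class~$i+1$ carry weightings as in Lemma~\ref{lem:color}~(i).
Let $P(e,e')$ be the weight between the out-port of~$e$ and the in-port of~$e'$.
By avoiding another negligible family, every cycle of~$F$ has $L/10$ red arcs in one part.

Call a class \emph{terminal} if its index is divisible by~$k$.
Select each red arc of a terminal class with probability~$d^2/L$.
It becomes a \emph{terminal} if none of the nearest $L/(4d^2)$ red arcs on either side along its cycle is selected.
Each of these arcs is a terminal with the same probability $\nu=\Theta(d^2/L)$.

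We consider relays $e_0,\ldots,e_k$ from a terminal to a terminal of the next terminal class, whose inner arcs are all red or all blue.
Such a relay has the \emph{mass} $\nu^{-1}\prod_iP(e_{i-1},e_i)$.
For either color, let $\phi_i(e)$ be the sum of $P(e_0,e_1)\cdots P(e_{i-1},e_i)$ over all sequences with inner arcs of that color from a terminal~$e_0$ to $e_i=e$.
Define $\phi'_i$ in the same way backwards.
By~\eqref{eq:spread}, \ref{t:weighted}, and Lemma~\ref{lem:lll}, we can fix the terminals such that
\begin{equation}\label{eq:phi}
\phi_i,\phi_i'\le1/d\ \text{ for }1\le i\le k,\qquad\phi_i,\phi_i'=(1\pm\tau)\nu\ \text{ for }r\le i\le k .
\end{equation}
Here we apply~\ref{t:weighted} to the selected arcs and to the selected arcs that are not terminals.
We can also ensure that every cycle in a terminal class has $\Omega(d^2)$ terminals, and that every other cycle meets red relays of total mass $\Omega(d^2)$.
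By~\ref{t:local}, in each part the terminal classes have the same number of terminals up to a factor $1\pm n^{-\omega(1)}$.
We make these numbers equal by discarding terminals, no two of which affect the same estimate.
By~\eqref{eq:phi}, the relays of one color that start, or end, at a given terminal have mass $1\pm O(\tau)$.
Those through a given inner arc have mass at most~$2/d$.

\emph{Random relays.}
Put $q:=1/(100k)$.
Select every red relay with probability $2q$ times its mass.
Keep it if it shares no arc with another selected red relay and if a further coin succeeds, so that it is kept with probability exactly $q$ times its mass.
Also take two independent samples of blue relays, selecting each with probability $d$ times its mass.

Fix a part and two consecutive terminal classes.
Consider the terminals of the first class that start no kept red relay, and those of the second that end none.
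Let $y_1,y_2$ be the weightings between these two sets in which every relay of the respective blue sample has weight $1/((1-q)d)$.
We forbid the following events.
\begin{enumerate}[label=(\alph*)]
\item A cycle outside the terminal classes meets no kept red relay.
\item For some $i\ge r$, a value of $\phi_i$ or $\phi'_i$, restricted to the remaining terminals, is not $(1-q)\nu(1\pm O(\tau))$.
\item A degree of $y_1$ or~$y_2$ is not $1+o(1)$, or an inner arc lies on more than $d/10$ selected blue relays.
\item At most $4j_0m$ selected blue relays, viewed as edges between terminals, form a connected graph with $m$ independent cycles.
\item There is a \emph{short tour} whose moves use distinct relays.
\end{enumerate}
A \emph{tour} is a closed sequence of moves and jumps, in alternation.
A move takes at least one step forward along a selected relay, and a jump advances by between $0$ and $dL$ arcs along a cycle of~$F$.
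A tour has $kt$ steps for some multiple~$t$ of~$m$, and it is \emph{short} if $t\le5d^3$.

The events (a)--(c) are negligible by~\ref{t:weighted}, and each depends on $n^{O(k)}$ variables.
By~\eqref{eq:spread}, two given terminals are joined by a selected relay with probability $O(d\kappa^{k/3}/\nu)$.
Choosing first a spanning tree, we see that the events~(d) involving a given variable have total probability at most $O(d)^{4j_0m}\,O(d\kappa^{k/3}/\nu)^{m-1}\le d^{-m}$.

For~(e), consider relays of one color with arc~$e$ in position~$i$ and arc~$e'$ in position $j>i$.
The expected number of selected ones is $O(d\phi_i(e)P^{j-i}(e,e')\phi'_{k-j}(e')/\nu)$.
This is $O(d\nu)P^{j-i}(e,e')$ if $r\le i<j\le k-r$, and it is always $O(d/\nu)P^{j-i}(e,e')$.
A tour with $kt$ steps has at most $2rt$ moves of the second kind.
The matrix of possible jumps has norm at most $dL+1$, and a short tour from a given arc can reach at most $\exp(d^4)$ ports.
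By~\eqref{eq:spread}, the tours with $kt$ steps through a given arc therefore have total probability at most
\[\bigl(O(d^2\nu L)\kappa^{1/3}\bigr)^{kt}\nu^{-4rt}\le d^{-kt}.\]
As $t\ge m$, Lemma~\ref{lem:lll} applies to all five families with $\rho\le d^{-m/2}$.

\emph{The weighting $y:=(y_1+y_2)/2$ is good with high probability.}
Given the red choices, $y_1$ and~$y_2$ have the same mean~$\bar y$.
By~(b), its degrees are $1\pm O(\tau)$.
We claim that it has expansion~$\Omega(\gamma)$.
Let $S$ be a set of its vertices with $|S|\le|S^c|$.
Form a random set~$\tilde S$ of blue arcs in positions $k/2$ and $k/2+1$.
Include each arc independently, with probability equal to the fraction of its value $\phi_{k/2}$ or $\phi'_{k/2-1}$ in~(b) that comes from~$S$.
Then
\[\bar y(\partial S)=\Omega\bigl(\nu\,\mathbb E\,P(\partial\tilde S)\bigr)=\Omega\bigl(\nu\gamma\,\mathbb E\min\{|\tilde S|,|\tilde S^c|\}\bigr)=\Omega(\gamma|S|).\]

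Let $P_1$ be the random walk given by~$y_1$.
By~(d), every ball of radius~$j_0$ in its graph is a tree plus fewer than $m$ edges.
By~\eqref{eq:norm}, the columns of $P_1^{j_0}$ have norm $O(d^{-j_0/2})$.
For a set~$S$ of size~$s$, let $\hat g$ be a sketch of~$1_S$ for $P_1^{j_0}$, and put $S_1:=\{P_1^{j_0}\hat g\ge\frac12\}$.
Since $\|1_S-P_1^{j_0}1_S\|_1=O(y(\partial S))$, we have
\[|S\bigtriangleup S_1|=O(y(\partial S)+\tau s).\]
For a fixed sketch, $S_1$ is independent of the second blue sample.
By Chernoff's inequality, $y_2(\partial S_1)$ and $\sum_{v\in S_1}\sgn(v)y_2(v)$ are within $\tau s$ of their values for~$\bar y$, except with probability $\exp(-\Omega(\tau^2s))$.
These events depend on $sn^{O(j_0k)}$ variables.
As $m$ is large, the bound survives the conditioning, and as $j_0$ is large, it survives a union bound over all sketches.
The same holds with the samples exchanged.
Now \eqref{eq:good} and the expansion follow as at the end of the proof of Lemma~\ref{lem:sample}.

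\emph{The new factor.}
By Lemma~\ref{lem:correct}, the selected blue relays carry a flow that sends one unit out of every remaining starting terminal and one unit into every remaining ending terminal.
By~(c), it passes at most one unit through every inner arc.
An integral such flow consists of disjoint relays.
We apply them and the kept red relays, in all parts and classes, and obtain a cycle factor.

By~(a), every old cycle is cut.
So every new cycle gives a tour, if its length is less than~$dL$.
In terminal classes only terminals are cut, so each passage through such a class has length at least $L/(4d^2)$.
Hence this tour is short.
Take a short tour with the fewest moves, and suppose that it has moves $i\to j$ and $i'\to j'$ on the same relay.
Then $i'<j$ or $i<j'$.
So one of the two sections between these moves can be closed by a single forward move, which gives a tour with fewer moves and no more steps.
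Thus the relays are distinct, contradicting~(e).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We need one more lemma, on the transition matrix~$P$ of the random walk on the nodes of a network.

\begin{lemma}\label{lem:mix}
For a linked network there is $T=n^{O(1)}$ such that $P^t(u,v)\le n^{O(1)}2^{-n}$ for all $t\ge T$ and all nodes $u,v$.
Moreover, for all $u,v$ there is $t\in[3T,8T]$ with $P^t(u,v)=\Omega(2^{-n})$.
\end{lemma}

\begin{proof}
By Cheeger's inequality, each part has second singular value at most $1-\Omega(\gamma^2)$.
So every distribution~$\mu$ satisfies $\|\mu P\|^2\le(1-\Omega(\gamma^2))\|\mu\|^2+n^{O(1)}2^{-n}$, which gives the first claim.

If a set of nodes has a sufficiently small boundary relative to its size, then it contains almost all ports of some part.
As the network is linked, it then contains almost all ports of every part.
Hence $P$ has conductance $n^{-O(1)}$.
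By~\cite{Mi}, the lazy walk is within a factor~2 of uniform after $8T$ steps, for some $T=n^{O(1)}$.
It makes at least $3T$ real steps except with probability $o(2^{-n})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the paths from Lemma~\ref{lem:paths}, and regard each path as a pair of free ports.
We have to join these pairs to a single cycle.

\emph{A linked network.}
We may assume that at least $2^n/n^{O(1)}$ pairs consist of ports of equal parity.
Otherwise, most 4-cycles in Lemma~\ref{lem:paths}~(iii) only meet pairs of opposite parity.
Choose $2^n/n^{O(1)}$ of these 4-cycles, far apart and on different pairs.
Add the two diagonals of each as virtual edges, which creates pairs of equal parity.
By Lemmas~\ref{lem:sparse} and~\ref{lem:correct}, the conclusions of Lemma~\ref{lem:paths} remain true.
In the final cycle, two such diagonals can be replaced by one of the two pairs of opposite edges of their 4-cycle, keeping a single cycle.

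Evenly many pairs have ends in different halves.
Group them in twos, and orient the two pairs of a group in opposite ways, at random.
Orient all other pairs independently at random.
In each half, exactly half of the ports are then out-ports.
Each half gives two balanced parts, one with even and one with odd out-ports.
As in the proof of Lemma~\ref{lem:color}, we obtain a network.
It is linked and has $2^n/n^{O(1)}$ flipping 4-cycles.

We choose large constants $R,\Gamma,K,\Gamma'$ in this order, and put $L:=n^\Gamma$.
By Lemma~\ref{lem:color}, we split the nodes into a \emph{main block} of $K$ classes, a bounded number of \emph{reservoirs} of $K$ classes each, and one further class.
On the main block and on each reservoir we use the weighting from Lemma~\ref{lem:color}~(ii).
The exponents in $n^{O(1)}$ below do not depend on these four constants.

\emph{A ring of short cycles.}
By Lemma~\ref{lem:long}, every class of the main block has a cycle factor with all lengths at least~$L$.
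Let $F$ be their union.
Divide its cycles into segments of between $L$ and~$2L$ arcs, and cut a random arc in every segment.
This leaves paths $P_1,\ldots,P_s$ of length at most~$4L$.
Choose independent random flipping 4-cycles $Z_1,\ldots,Z_s$ in the further class, and fix two opposite edges $z_i,z_i'$ of each~$Z_i$.
We close $P_i$ to a cycle~$C_i$ by three walks: from $P_i$ to~$z'_{i-1}$, from $z'_{i-1}$ to~$z_i$, and from $z_i$ to~$P_i$.
Indices are taken modulo~$s$, and each edge $z_i,z_i'$ is used together with its two nodes.

Each walk runs in a reservoir.
Its first and last nodes are random neighbors of the two ports to be joined, chosen by the weightings~$x_{ij}$.
In between it is a random walk conditioned on these nodes, with the length given by Lemma~\ref{lem:mix}.
We refer to the cut arcs, the 4-cycles, and the walks as \emph{pieces}.
Every piece shares random choices with only $O(1)$ others, so we can give different reservoirs to walks that share choices.

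We forbid two kinds of events.
The first is that two independent pieces have nodes with ports at distance at most~$2R$.
By Lemma~\ref{lem:mix}, either half of a walk has distribution at most $n^{O(1)}$ times that of an unconditioned walk from its end.
As the transition matrices are doubly stochastic, the expected number of pieces at any node is $n^{O(1)}/L$.
So the events of the first kind involving a given piece have total probability $n^{2R+O(1)}/L$.

The second kind is that two nodes at least $K/2$ steps apart on one walk have ports at distance at most two.
By Lemma~\ref{lem:mix} and~\eqref{eq:spread}, this has probability $n^{O(1)}\kappa^{K/6}$ for each walk.
By Lemma~\ref{lem:lll}, all these events can be avoided.
Nodes fewer than $K/2$ steps apart lie in different classes, so the~$C_i$ are disjoint cycles.

Every port has $O(K)$ neighbors on pieces, and every ball of radius~$R$ contains $n^{O(1)}$ of their ports.
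The cycles~$C_i$ use equally many out-ports and in-ports in each part.
By Lemmas~\ref{lem:color}~(ii), \ref{lem:sparse}, and~\ref{lem:correct}, the nodes outside all~$C_i$ therefore form a network.
By Lemma~\ref{lem:long}, it has a cycle factor~$F'$ with all lengths at least~$n^{\Gamma'}$.

\emph{Attaching the long cycles.}
For every cycle of~$F'$, choose a random arc~$e$ on it and a random closed relay $e,e_1,\ldots,e_t,e$ with $e_1,\ldots,e_t\in F$.
The arcs $e_1$ and~$e_t$ are chosen by the weightings~$x_{ij}$.
In between we take the random walk on the arcs of~$F$ given by the weighting of the main block, conditioned on $e_1$ and~$e_t$.
This walk stays in one part, so by Cheeger's inequality it is within a factor $1+o(1)$ of uniform after $t/4$ steps, for some $t=n^{O(1)}$.

By~\eqref{eq:spread}, and since the cut arcs have mutual distance more than~$2R$, the relay contains a cut arc with probability $O(\kappa^{1/3}+t\kappa^{R/10})=o(1)$.
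It meets some path~$P_i$ twice with probability $O(t^2L\kappa^{K/6})=o(1)$, as two such visits are at least $K/2$ steps apart.
We condition each relay on avoiding both events.
The expected number of relays at any arc of~$F$ is $O(tn^{-\Gamma'})$.
By Lemma~\ref{lem:lll}, we can thus choose the relays such that no two of them meet the same~$P_i$.

Each relay has one arc on its cycle of~$F'$, and its other arcs on distinct cycles~$C_i$.
Applying it joins all these cycles to one.
After applying all relays, we have a cycle factor in which every cycle contains all nodes of some~$C_i$.

\emph{Flipping 4-cycles.}
For $i=1,\ldots,s$ in turn, if $z_i$ and~$z_i'$ lie on different cycles, then replace them by the other two edges of~$Z_i$.
This joins the two cycles.
Afterwards the nodes of $C_i$ and~$C_{i+1}$ lie on a common cycle for all~$i$, so only one cycle is left.
Expanding the nodes to paths and replacing the virtual edges gives a Hamilton cycle of~$Q_n$ that contains~$M$.
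\end{proof}

\end{document}
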